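\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lap}{\lessapprox}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bn}{\mathbf n}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sG}{\mathsf G}
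\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sW}{\mathsf W}
\DeclareMathOperator{\aconv}{aconv}

\begin{document}

\title[NLS on the $2d$ sphere at negative regularities]{Probabilistic well-posedness for the cubic Schr\"odinger equation on the $2d$ sphere: negative regularities and the Gibbs measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost sure local well-posedness of the Wick-ordered cubic Schr\"odinger equation on $\Sp$ for Gaussian data of any Sobolev regularity larger than $-\frac13$. This was known for positive regularities. At regularity $-\frac13$ the Wick-ordered nonlinearity of the data diverges. As a consequence of the local theory, the Galerkin flows with Gibbs data converge, globally in time, to a flow that preserves the Gibbs measure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

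\section{Introduction}

\subsection{Context}
The cubic Schr\"odinger equation (NLS) on $\Sp$ is locally well-posed in $H^\sigma$ for $\sigma>\frac14$ \cite{BGT2}, and its flow is not uniformly continuous for $0\le\sigma<\frac14$ \cite{BGTi}. With Gaussian data one can do better. On $\mathbb T^2$, Bourgain \cite{Bo} reached the support of the Gibbs measure by using that the first Picard iterate is smoother than the data. On the sphere this smoothing fails \cite{BCLST}. Burq, Camps, Sun and Tzvetkov \cite{BCST} overcame this for data of any positive regularity, by adapting the random averaging operators of Bringmann \cite{Br} and Deng, Nahmod and Yue \cite{DNY1}.

The Gibbs measure lies just outside the range of \cite{BCST}. A treatment of this endpoint is announced there. To our knowledge it has not appeared, and the available dynamics are the weak solutions of Oh and Thomann \cite{OT}, obtained by compactness. For radial problems on the disc and the ball, see \cite{FW,BCSTball}. Here we construct strong solutions up to a third of a derivative below the Gibbs measure.

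\subsection{Setup and main results}
We give $\Sp$ total measure one and consider
\begin{equation}\label{NLS}
i\partial_tu-(1-\Delta)u=\cN(u):=(|u|^2-2\|u\|_{L^2}^2)u .
\end{equation}
Let $E_n$ be the space of spherical harmonics of degree $n$. It has dimension $d_n=2n+1$, and $1-\Delta=\lambda_n^2:=n^2+n+1$ on it. Let $\pi_n$ be the projector on $E_n$ and $\Pi_N=\sum_{n\le N}\pi_n$. Given orthonormal bases $(\mathbf b_{n,k})$ of the $E_n$ and independent standard complex Gaussians $g_{n,k}$, set
\[
\phi=\sum_{n\ge0}\lambda_n^{-\alpha}\sum_{|k|\le n}g_{n,k}\mathbf b_{n,k}.
\]
Almost surely, $\phi\in H^\sigma$ exactly when $\sigma<\alpha-1$. We denote its law by $\mu_\alpha$. Let $u_N$ be the global smooth solution \cite{BGT} of \eqref{NLS} with data $\Pi_N\phi$.

\begin{theorem}\label{thm:main}
Let $\alpha>\frac23$. Almost surely there is $T>0$ such that $(u_N)_{N\ge1}$ converges in $C([-T,T];H^\sigma(\Sp))$ for every $\sigma<\alpha-1$. The limit $u$ solves \eqref{NLS}, in the sense that
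\begin{equation}\label{sense}
\lim_{M\to\infty}\cN(\Pi_Mu)=i\partial_tu-(1-\Delta)u\quad\text{in }\mathcal D'((-T,T)\times\Sp).
\end{equation}
\end{theorem}

The main theorem of \cite{BCST} is the case $\alpha>1$. For $\alpha>\frac54$ the statement follows from \cite{BGT2}, so we assume $\frac23<\alpha\le\frac54$ from now on.

Let $\Phi_N(t)$ be the flow of the Galerkin equation $i\partial_tu-(1-\Delta)u=\Pi_N\cN(\Pi_Nu)$. For $\alpha=1$, put $\sigma_N=\E\|\Pi_N\phi\|_{L^2}^2$ and define the probability measures
\[
d\rho_N\propto\exp\Big(-\frac12\int_{\Sp}\big(|\Pi_Nu|^4-4\sigma_N|\Pi_Nu|^2+2\sigma_N^2\big)\Big)d\mu_1 .
\]
Their densities converge in $L^p(\mu_1)$ for all $p<\infty$ \cite{OT}. The limit $\rho$ is the Gibbs measure.

\begin{theorem}\label{thm:gibbs}
For all $T>0$ and $\sigma<0$, the maps $\phi\mapsto\Phi_N(\cdot)\phi\in C([-T,T];H^\sigma)$ converge in $\rho$-probability. The limit $\Phi(t)$ preserves $\rho$, and for all $t,t'$ we have $\Phi(t+t')=\Phi(t)\Phi(t')$ almost everywhere. Almost every trajectory solves \eqref{NLS} on $\mathbb R$ in the sense \eqref{sense}, and agrees near $t=0$ with the solution of Theorem~\ref{thm:main}.
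\end{theorem}

\subsection{Structure of the nonlinearity}
For integers $\nu,\mu$ put
\[
\cT_\nu(V)=\sum_{\lambda_n^2-\lambda_{n'}^2=\nu}\pi_nV\pi_{n'},\qquad
Q_\mu(f,h)=\sum_{\lambda_m^2-\lambda_{m'}^2=\mu}(1-\pi_0)\big(\pi_mf\,\overline{\pi_{m'}h}\big).
\]
For $\bn=(n_0,n_1,n_2,n_3)$ let $\iota(\bn)=1$ if $\{n_0,n_2\}\cap\{n_1,n_3\}=\emptyset$, let $\iota(\bn)=-1$ if at least three entries are equal, and let $\iota(\bn)=0$ otherwise. Let $\mathcal Z_\Omega$ be the set where $\iota\ne0$ and $\lambda_{n_0}^2-\lambda_{n_1}^2+\lambda_{n_2}^2-\lambda_{n_3}^2=\Omega$, and put
\[
\cR_\Omega(f_1,f_2,f_3)=\sum_{\bn\in\mathcal Z_\Omega}\iota(\bn)\,\pi_{n_0}\big(\pi_{n_1}f_1\,\overline{\pi_{n_2}f_2}\,\pi_{n_3}f_3\big).
\]
We have $1=\iota+\mathbf 1_{n_0=n_1\text{ or }n_2=n_3}+\mathbf 1_{n_0=n_3\text{ or }n_2=n_1}$. Hence the equation for $v=\e^{it(1-\Delta)}u$ is
\begin{equation}\label{eqv}
i\partial_tv=2\sum_{\nu\mu=0}\e^{it(\nu-\mu)}\cT_\nu\big(Q_\mu(v,v)\big)v+\sum_\Omega\e^{it\Omega}\cR_\Omega(v,v,v).
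\end{equation}
The terms with $\nu=0$ act on each $E_n$ by a self-adjoint operator and gain no regularity. The unitary operators that they generate will be called \emph{gauges}.

\subsection{The ansatz}
We write $v=\sum_K\sum_{k\le k_0}x_K^k$, where $x_K^k$ is a polynomial in the Gaussians of frequency about $K$. The term $x_K^0$ is a gauge applied to the data, the terms with $0<k<k_0$ come from iterating the other interactions, and $x_K^{k_0}$ is a remainder of regularity above $\frac13$. The coefficients of these polynomials may depend on \emph{all} the Gaussians. They are only required to lie in certain sets of small entropy, which are determined by the lower frequencies. This leads to the following more precise statement.

\begin{theorem}\label{thm:precise}
Let $\frac23<\alpha\le\frac54$. There are $\sigma_0>\max(0,\alpha-1)$ and a random time $T$, with $\PP(T<\tau)\le C_p\tau^p$ for all $p$, such that almost surely the following holds. The sequences $u_N$ and $\Phi_N(\cdot)\phi$ converge to the same limit $u$ in $C([-T,T];H^\sigma)$ for all $\sigma<\alpha-1$, and \eqref{sense} holds. Moreover
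\[
u=\psi+w,\qquad \|\pi_n\psi(t)\|_{L^2}=\|\pi_n\phi\|_{L^2}\ \text{ for all }n,t,\qquad w\in C([-T,T];H^{\sigma_0}).
\]
\end{theorem}

\subsection{Main ideas of the proof}\

\smallskip\noindent$-$ \emph{Anticipating gauges.} In \cite{Br,DNY1,BCST} the operator acting on the data at frequency $K$ is independent of these data. When $\alpha<1$ the high frequencies carry infinite mass, and their resonant interactions with one another are not perturbative. We put the slowly varying part of these interactions into the gauge and prove estimates that are uniform over a class of gauges. Unitarity cancels the leading Wick contraction, as in \cite{DNY3,BCST}.

\smallskip\noindent$-$ \emph{Entropy.} We measure sets of operators by a quantity modelled on Talagrand's description of Gaussian suprema by convex hulls \cite{Ta}; see also \cite{KMR}. Applied to white noise at frequency $K$, a set of size one behaves like white noise plus an arbitrary vector of norm $K^{1/3}$.

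\smallskip\noindent$-$ \emph{Derivatives instead of diagrams.} A polynomial is controlled through its derivative, by Pisier's inequality \cite{Pi}. This is in the spirit of the spectral gap approach to singular SPDEs \cite{LOTT}. By the Leibniz rule, iterates of all orders reduce to \emph{bilinear} estimates for white noise. These follow from tensor norm bounds, as in \cite{DNY2}, and from the $SO(3)$ symmetry.

\subsection{Remark on the exponent $\frac23$}
At this exponent the equation stops making sense at the initial time.

\begin{proposition}\label{prop:sharp}
If $\alpha\le\frac23$, then $|\int_{\Sp}\cN(\Pi_N\phi)|\to\infty$ in probability. In particular $\partial_tu_N(0)$ does not converge in $\mathcal D'(\Sp)$.
\end{proposition}

This does not exclude that $u_N$ itself converges. The probabilistic scaling heuristic of \cite{DNY1} suggests the threshold $\alpha=\frac12$, and we do not decide what happens for $\frac12<\alpha\le\frac23$. Nor do we globalize the solutions when $\alpha\neq1$.

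\section{Dictionary of notations}

\begin{itemize}
\item \emph{Parameters.} We fix $\kappa=\min(\frac1{100},\frac12(\alpha-\frac23))$ and
\[
a=\tfrac23+\kappa,\quad s=\tfrac13+\kappa,\quad c=\tfrac\kappa{300},\quad k_0=\lceil 2/c\rceil,\quad \delta=\tfrac{\kappa}{k_0+1},\quad q=3^{k_0+1}.
\]
Then we take $\theta>0$ small compared with $\delta$, and set $b=\frac12+\theta$, $b'=\frac12-2\theta$. Constants may depend on these parameters.

\item \emph{Scales.} The letters $K,A,B$ denote powers of $q$, called scales. Let $\mathbf P_K=\Pi_K-\Pi_{K/q}$, with $\mathbf P_1=\Pi_1$. Let $H_K=\Pi_{qK}L^2$, and let $\sB_K$ be its unit ball.

\item \emph{Probability.} We write $\mathbf P_K\phi=(1-\Delta)^{-\alpha/2}g_K$, so that $g_K$ is a standard Gaussian vector of $\mathbf P_KL^2$. The $\sigma$-algebras $\mathcal B_{<K}$ and $\mathcal B_{\le K}$ are generated by the $g_A$ with $A<K$ and $A\le K$. Integration in $g_K$ is denoted by $\E_K$. The symbols $G_K,G'_K$ denote standard Gaussian vectors of $H_K$, independent of everything else.

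\item \emph{Estimates.} For a random or deterministic $X\ge0$, we write $X\lap_KY$ if $\|X\|_{L^p(\PP)}\le C_{p,\epsilon}K^\epsilon Y$ for all $p<\infty$ and $\epsilon>0$. We drop the index when it is the largest scale present. Such bounds are stable under products, under conditional $L^p$ norms, and under maxima of $K^{O(1)}$ terms.

\item \emph{Operators.} Operators are real-linear unless stated otherwise. An operator is \emph{block diagonal} if it is complex-linear and commutes with all $\pi_n$. With $S^4$ the Schatten norm, put
\[
\|\cL\|_\sharp^2=\sum_n\big(\|\pi_n\cL\|_{S^4}^2+\|\cL\pi_n\|_{S^4}^2\big),\qquad \|\cL\|_\natural=\sum_n\|\pi_n\cL\pi_n\|_{\HS}.
\]
On $H_K$, H\"older's inequality and the triangle inequality give
\begin{equation}\label{sharp}
\begin{gathered}
K^{-1/4}\|\cL\|_{\HS}\lesssim\|\cL\|_\sharp\lesssim\|\cL\|_{\HS},\qquad \|\cL\|_\natural\lesssim K^{1/2}\|\cL\|_{\HS},\qquad \|\cL\cL'\|_\natural\le\|\cL\|_\sharp\|\cL'\|_\sharp,\\
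\|\cL\cL'\|_\sharp\le\|\cL\|_\sharp\|\cL'\|+\|\cL\|\|\cL'\|_\sharp,\qquad \|\cL\|_\sharp^2\le2\sum_{n,n'}\|\pi_n\cL\pi_{n'}\|_{S^4}^2 .
\end{gathered}
\end{equation}
Composition on either side with a block diagonal contraction increases neither norm.

\item \emph{Potentials.} We set
\[
\|V\|_{\cV_K}=\sup\big\{\|\pi_nV\pi_{n'}\|:\ n=n'\ \text{ or }\ n,n'\le qK\big\}.
\]
The operator $\e^{\Delta/L^2}$ is an average of rotations, hence a contraction for this seminorm. We put
\[
m_L=1-\e^{\Delta/L^2},\qquad \cS^L_{\nu,\mu}(f_1,f_2,f_3)=\cT_\nu\big(m_LQ_\mu(f_3,f_2)\big)f_1 .
\]
The symbol of $m_L$ on $E_\ell$ is $O(\min(1,\ell^2/L^2))$. Finally, let $\eta_\mu(B)=(1+|\mu|^{1/2}/B)^{1/2}$. If $\lambda_m^2-\lambda_{m'}^2=\pm\mu$ and $m'\le qB$, then $m\lesssim B\eta_\mu(B)^2$.

\item \emph{Tensors.} For a tensor $\cM$ and a set $I$ of its slots, $\|\cM\|_I$ is its operator norm from the Hilbert tensor product of the other slots to that of the slots in $I$. The output of a trilinear map is slot $0$.
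\end{itemize}

\section{Eigenfunction estimates and Gaussian potentials}

\subsection{Products of spherical harmonics}
Let $P_n$ be the Legendre polynomials, and let $\int$ denote the mean over $[-1,1]$. Adams' formula \cite{Ad} states that $\int P_\ell P_mP_{m'}$ vanishes unless $j=\frac12(\ell+m+m')$ is an integer with $j\ge\ell,m,m'$. In that case, with $\beta_k=4^{-k}\binom{2k}k$,
\begin{equation}\label{Adams}
\int P_\ell P_mP_{m'}=\frac{\beta_{j-\ell}\beta_{j-m}\beta_{j-m'}}{(2j+1)\beta_j}\sim\big(\la j\ra\la j-\ell\ra\la j-m\ra\la j-m'\ra\big)^{-1/2}.
\end{equation}
The product map $M:E_m\otimes E_{m'}\to L^2$ satisfies $MM^*=\sum_\ell c_\ell(m,m')\pi_\ell$, where
\[
c_\ell(m,m')=d_md_{m'}\int P_\ell P_mP_{m'},\qquad \sum_\ell d_\ell c_\ell(m,m')=d_md_{m'} .
\]
Indeed, the kernel of $MM^*$ is $d_md_{m'}(P_mP_{m'})(x\cdot y)$.

\begin{lemma}
For $m\le m'$ and $J\ge1$,
\begin{gather}
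c_\ell(m,m')\lesssim\la m\ra^{1/2}+\la m\ra\la\ell\ra^{-1/2},\qquad \sum_{\ell\le J}d_\ell c_\ell(m,m')\lesssim Jd_m,\label{c1}\\
\la\ell\ra c_\ell(m,m)\lesssim\la m\ra+\la\ell\ra^{3/2},\qquad \sum_{m\le J}\la\ell\ra c_\ell(m,m)\lesssim J^2.\label{c2}
\end{gather}
\end{lemma}

\begin{proof}
In \eqref{Adams} we have $(j-\ell)+(j-m')=m$, $j-m\ge\ell/2$ and $m'\le\min(j,m+\ell)$. This gives the first bound. The second is trivial if $m'\le4J$. Otherwise $d_\ell c_\ell\lesssim d_m\la\ell\ra^{1/2}\la\ell-m'+m\ra^{-1/2}$ for $\ell\le J$, and we sum. Finally, \eqref{c2} follows from $\la\ell\ra c_\ell(m,m)\lesssim\la m\ra^{3/2}\la2m-\ell\ra^{-1/2}$.
\end{proof}

Let $\cM_\bn$ be the form $\int_{\Sp}f_0f_1f_2f_3$ on $\prod E_{n_i}$. Conjugating some factors changes none of its norms. Write $d_i=d_{n_i}$ and $\Lambda=(d_0d_1d_2d_3)^{1/2}$.

\begin{lemma}\label{lem:block}
Let $\mathfrak d=\min|n_1\pm n_2\pm n_3|$. Up to a factor $C\log(2+n_2+n_3)$,
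\begin{equation}\label{HS}
\|\cM_\bn\|_{\HS}^2\le\Lambda,\qquad \|\cM_\bn\|_{\HS}^2\le d_0\,(d_1d_2d_3)^{1/2}\la\mathfrak d\ra^{-1/2}.
\end{equation}
For distinct $i,j,l$,
\begin{equation}\label{flat}
\|\cM_\bn\|_{\{i\}}^2=\frac{\|\cM_\bn\|_{\HS}^2}{d_i},\qquad
\|\cM_\bn\|_{\{i,j\}}^2\lesssim\min\Big(\frac{\|\cM_\bn\|_{\HS}^2}{\la n_i-n_j\ra},\ d_j\|\cM_\bn\|_{\{i\}}^2,\ d_jd_l\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\|\cM_\bn\|_{\HS}^2=\Lambda^2\int\prod P_{n_i}$. The bound $|P_n(\cos\vartheta)|\lesssim(1+n\sin\vartheta)^{-1/2}$ gives the first estimate, and also the second if $\mathfrak d\le2n_0$. Suppose $\mathfrak d>2n_0$. The product $P_{n_0}P_{n_1}$ is a convex combination of the $P_\ell$ with $|\ell-n_1|\le n_0$. If $\int P_\ell P_{n_2}P_{n_3}\neq0$, the three differences in \eqref{Adams} are at least $\mathfrak d/4$. Hence $\ell\ge n_0$, so $d_1\lesssim d_\ell$, and the integral is $O((\mathfrak d\,d_\ell d_2d_3)^{-1/2})$.

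The tensor is $SO(3)$-invariant, so the identity in \eqref{flat} is Schur's lemma. Every irreducible component of $E_{n_i}\otimes E_{n_j}$ has dimension at least $2|n_i-n_j|+1$, which gives the first term of the minimum. The second follows by expanding slot $j$ in a basis. The third follows from $\|M\|^2\lesssim\min(d_m,d_{m'})$, a consequence of \eqref{c1}.
\end{proof}

Using \eqref{flat} for the larger of $n_0,n_1$, we get, for $\Gamma\in E_{n_2}\otimes E_{n_3}$,
\begin{equation}\label{blockop}
\|\cM_\bn(\Gamma)\|_{E_{n_1}\to E_{n_0}}\lesssim\log(2+n_2+n_3)\,(d_2d_3)^{1/4}\|\Gamma\| .
\end{equation}
The blocks of $\cS^L_{\nu,\mu}$ are also invariant. Their squared Hilbert--Schmidt norm is $\sum_\ell m_L(\ell)^2d_\ell c_\ell(n_0,n_1)c_\ell(n_2,n_3)$, which is at most that of $\cM_\bn$. So the first bound in \eqref{HS} and its consequences hold for them too, in any order of the slots.

\begin{lemma}\label{lem:count}
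An element of $\mathcal Z_\Omega$ with entries $O(K)$ is determined, up to $\lap_K1$ choices, by each of the following:
\begin{enumerate}
\item two of its entries;
\item one entry, and one of the numbers $n_i\pm n_j\pm n_l$ formed with the three others;
\item one entry, if it is known that $n_0=n_i$ for some $i\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If three entries are equal, any entry determines the others up to $O(1)$ choices. Otherwise we use $4\lambda_n^2=d_n^2+3$ and the divisor bound: for $r\neq0$, each of the equations $xy=r$, $x^2+y^2=r$ and $2x^2-y^2=r$ has $\lap1$ solutions of size $O(K)$. This gives (1) and (3). For (2), let $x_i=\pm d_{n_i}$, and label the slots so that $i$ and $j$ have the same parity. Then
\[
x_i^2+x_j^2-x_l^2=(x_i+x_j+x_l)^2-2(x_i+x_l)(x_j+x_l),
\]
so the last product is known. It is nonzero because $n_l\ne n_i,n_j$.
\end{proof}

\subsection{Gaussian estimates}
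We use the noncommutative Khintchine inequality in its iterated form \cite{HP}. Suppose that one or two slots of a tensor of dimension $K^{O(1)}$ are filled with independent standard Gaussian vectors. Then the resulting tensor satisfies
\begin{equation}\label{NCK}
\|\cM(G,\dots)\|_I\lap_K\max_{I'}\|\cM\|_{I\cup I'},
\end{equation}
where $I'$ runs over the subsets of the Gaussian slots. We also use that the moments of a seminorm of a centered Gaussian vector increase with its covariance.

\begin{lemma}\label{lem:flat}
Let $\cM$ be a sum of blocks indexed by quadruples $\bn$ with entries $O(K)$ and $n_3\le qB$. Assume that $(n_0,n_3)$ and $(n_1,n_2)$ determine each other up to $\lap1$ choices, and that each block has $\{0\}$-norm at most $\beta$. If $h$ or $G_B$ is inserted in slot $3$, then
\[
\|\cM(h)\|_{\{0\}}\lap\beta\|h\|,\qquad \|\cM(G_B)\|_{\{0\}}\lap\beta B^{1/2}.
\]
\end{lemma}

\begin{proof}
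For the first bound, apply Cauchy--Schwarz to $\beta\sum_\bn\|\Gamma_{n_1n_2}\|\,\|\pi_{n_3}h\|\,\|\pi_{n_0}f\|$. For the second, use \eqref{NCK}. Each $n_0$ occurs in $\lap B$ blocks, so $\|\cM\|_{\{0\}}^2\lap\beta^2B$. Expanding slot $3$ of each block in a basis gives $\|\cM\|_{\{0,3\}}^2\lap\beta^2B$.
\end{proof}

The next lemma uses the classical relation between $\pi_nV\pi_n$ and the averages of $V$ over great circles \cite{Gu}. The uniformity in $n$ will be important.

\begin{lemma}\label{lem:noise}
Let $\xi$ be the standard Gaussian vector of $\Pi_{2qK}L^2$ equipped with the $H^{1/2}$ norm. Then $\|\xi\|_{\cV_K}+\|\xi\|_{H^{-1/2}}\lap1$.
\end{lemma}

\begin{proof}
The second bound is immediate. For the first, by a dyadic decomposition it suffices to prove $\|V\|_{\cV_K}\lap J^{1/2}$, where $V$ is the standard Gaussian of $\Pi_JL^2$ and $J\lesssim K$. For the blocks with $n,n'\le CK^8$ this follows from \eqref{NCK} and \eqref{c1}.

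Let now $n>CK^8$. For $\omega\in\Sp$ let $\mathbf e_\omega\in E_n$ be a unit highest weight vector with axis $\omega$. Then $|\mathbf e_\omega(x)|^2$ is proportional to $(1-(x\cdot\omega)^2)^n$, and $|\la\mathbf e_\omega,\mathbf e_{\omega'}\ra|^2=(\frac{1+\omega\cdot\omega'}2)^{2n}$. The map
\[
\mathrm{Op}(F)=d_n\int F(\omega)\,\mathbf e_\omega\otimes\overline{\mathbf e_\omega}\,d\omega
\]
is positive and $\mathrm{Op}(1)=\mathrm{Id}$, so $\|\mathrm{Op}(F)\|\le\|F\|_{L^\infty}$. On $E_\ell$, the maps $\mathrm{Op}$ and $F\mapsto\pi_nF\pi_n$ are proportional by Schur's lemma. By the Funk--Hecke formula, testing them on $\mathbf e_\omega$ gives $(1+O(\ell^2/n))F(\omega)$ and $(P_\ell(0)+O(\ell^2n^{-1/2}))F(\omega)$ respectively. Therefore
\[
\|\pi_nV\pi_n\|\le\Big\|\sum_\ell P_\ell(0)\pi_\ell V\Big\|_{L^\infty}+CJ^{-1}\|V\|_{L^2}.
\]
The right side does not depend on $n$. The sum is a Gaussian polynomial of degree $J$ with pointwise variance $\sum_{\ell\le J}d_\ell P_\ell(0)^2\lesssim J$, and the claim follows.
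\end{proof}

For $B\le K$ and $y\in H_B$, let $Q_\mu^y=Q_\mu(\cdot,y)$, acting on $H_K$. If $V$ has mean zero, then
\begin{equation}\label{adj}
\Pi_{qK}\cT_\nu(V)y=(Q_\nu^y)^*V,\qquad\text{and always}\quad Q_\mu(y,f)=\overline{Q_{-\mu}^yf}.
\end{equation}
Let $\varpi_B$ be the multiplier $(\la\ell\ra+B/\la\ell\ra)^{-1/2}$, and put
\[
\|y\|_{\mathcal Q_{B,K}}=\max_\mu\frac1{\eta_\mu(B)}\Big(B^{-1}\|Q^y_\mu\|_{L^2\to H^{1/2}}+B^{-3/4}\Big(\sum_m\|\varpi_BQ_\mu^y\pi_m\|_{S^4}^2\Big)^{1/2}\Big).
\]

\begin{lemma}\label{lem:Q}
Let $B\le A\le K$, $\eta=\eta_\mu(B)$ and $h\in\sB_B$. Then
\begin{enumerate}
\item $\|G_B\|_{\mathcal Q_{B,K}}\lap1$ and $\|Q_\mu(G_A,\cdot)\|_{H_B\to H^{1/2}}\lap\eta(AB)^{1/2}$;
\item $\|Q_\mu^h\|_{L^2\to L^2}\lap B^{1/4}$, $\|Q_\mu^h\|_{\HS(L^2,H^{-1/2})}\lap1$ and $\|Q_\mu^h\|_{\HS(L^2,L^2)}\lesssim\eta B^{1/2}$;
\item $\|\cT_\nu(V)\|_{\HS(H_K)}\lap K\|V\|_{H^{-1/2}}$.
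\end{enumerate}
\end{lemma}

\begin{proof}
In the pairs $(m,m')$ that occur in $Q_\mu$ with $m'\le qB$, each entry determines the other, and $m$ and the output degree $\ell$ are $O(\eta^2B)$. If $\mu\ne0$ there are $\lap1$ pairs. Thus \eqref{c1} and \eqref{c2} give
\begin{equation}\label{pairs}
\sum_{(m,m')}\la\ell\ra c_\ell(m,m')\lap\eta^2B^2 .
\end{equation}
Regard $Q_\mu$ as a tensor with values in $H^{1/2}$. Its squared norm with respect to the output slot is bounded by \eqref{pairs}. With respect to the two input slots it is $\lesssim\eta^2Bd_{m'}$ and $\lesssim\eta^2Bd_m$. Now \eqref{NCK} gives the two operator bounds in (1).

For the $S^4$ bound, note that $\sum_\ell\la\ell\ra^{-1}d_\ell c_\ell\lap\min(d_m,d_{m'})$ by \eqref{c1}. If $\mu\neq0$, each block $\varpi_BQ_\mu^{G_B}\pi_m$ therefore has squared Hilbert--Schmidt norm $\lap B$. If $\mu=0$, then also $\varpi_B^2c_\ell\lesssim1$ by \eqref{c2}. So each of the $O(B)$ blocks has norm $\lap1$ and rank $O(B)$. This proves (1).

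The Hilbert--Schmidt bounds in (2) follow from the same sums and Schur's lemma. The operator bound follows from $\|\pi_mf\,\pi_{m'}h\|_{L^2}\lap B^{1/4}\|\pi_mf\|\|\pi_{m'}h\|$, which is a case of \eqref{blockop}. Finally, (3) is \eqref{pairs} with $B=K$.
\end{proof}

\section{Functional spaces for sets and for functions}

\subsection{An entropy norm for sets}
Let $X$ be a finite-dimensional seminormed space and $K$ a scale. Put $\Theta(p)=1+K^{-1/3}\sqrt p$, so that $\Theta(p+p')\le\Theta(p)\Theta(p')$. A \emph{list} is a finite family $(x_i)$ in $X$ with numbers $p_i\geq0$ such that
\[
\sum_i\e^{-p_i}\le1,\qquad \Theta(p_i)\|x_i\|\le1 .
\]
For a bounded set $\sS\subset X$ define
\[
[\sS]_{X,K}=\inf\Big\{\sum_jr_j:\ \sS\subset\sum_jr_j\aconv\mathsf X_j\Big\}.
\]
Here the sums are finite, $r_j\ge0$, the $\mathsf X_j$ are lists, and $\aconv$ is the real absolutely convex hull. This quantity is nonincreasing in $K$ and dominates $\sup_\sS\|x\|$, with equality for singletons. For operator norms we write $[\sS]_K$.

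\begin{definition}
A function $\Psi\ge0$ on bounded sets is \emph{$K$-tame} if it is monotone, positively homogeneous, subadditive for sums of sets, unchanged by $\aconv$, and if for finite unions
\[
\Psi\Big(\bigcup_i\sS_i\Big)\le\max_i\Theta(p_i)\Psi(\sS_i)\qquad\text{whenever }\sum_i\e^{-p_i}\le1 .
\]
\end{definition}

The supremum of a seminorm is tame. A $K$-tame function is $B$-tame for $B\le K$. If $\Psi$ is tame, $\cM$ is bilinear and $\sS'$ is a fixed set, then $\sS\mapsto\Psi(\cM(\sS,\sS'))$ is tame.

\begin{lemma}\label{lem:ent}
\begin{enumerate}
\item $[\,\cdot\,]_{X,K}$ is $K$-tame, and $[\sS\sS']_K\le[\sS]_K[\sS']_K$ for sets of operators.
\item Let $F:\mathbb R^d\to X$ be linear, and $m=\E\|FG\|$ with $G$ standard Gaussian. If $\sS$ lies in the image of the unit ball and $r=\sup_\sS\|x\|$, then $r\lesssim m$ and
\[
[\sS]_{X,K}\lesssim r+K^{-1/3}m\log(2+d).
\]
\end{enumerate}
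\end{lemma}

\begin{proof}
(1) The products of the elements of two lists form a list, with weights $p+p'$. For unions, suppose $\Theta(p_i)\sS_i\subset\sum_jr_{ij}\aconv\mathsf X_{ij}$ with $\sum_jr_{ij}=1$. After splitting terms we may assume that $r_{ij}$ does not depend on $i$. For each $j$ the set $\bigcup_i\Theta(p_i)^{-1}\mathsf X_{ij}$ is a list, again by adding weights. The other properties are clear.

(2) The bound $r\lesssim m$ follows by conditioning on one coordinate of $G$. By the dual Sudakov inequality \cite[\S3.3]{LT} and the volume bound, $\sS$ has a $2^{-j}r$-net with $\e^{p_j}$ points, where $\sqrt{p_j}\lesssim\min(2^jm/r,\sqrt{d(j+1)})$. Chaining along these nets gives $[\sS]\lesssim\sum_j2^{-j}r\,\Theta(p_j)$, which is the claim.
\end{proof}

In particular, a union of $K^{O(1)}$ sets costs only a constant factor.

\subsection{Fourier restriction spaces}
For a Banach space $X$, let $\cH^\beta(X)$ be the space of $2\pi$-periodic distributions with $\sum_\tau\la\tau\ra^{2\beta}\|\widehat F(\tau)\|_X^2<\infty$. Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $T\le1$ let $\mathcal I_TF=-i\chi(t/T)\int_0^tF$, extended periodically. For trilinear maps $\cM_\Omega$ we have
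\begin{align}
\|\mathcal I_TF\|_{\cH^b}&\lesssim T^\theta\|F\|_{\cH^{-b'}},\qquad\qquad \|\e^{it\Omega}F\|_{\cH^{-b'}}\lesssim\la\Omega\ra^{-b'}\|F\|_{\cH^b},\label{duh}\\
\Big\|\sum_\Omega\e^{it\Omega}\cM_\Omega(F_1,F_2,F_3)\Big\|_{\cH^{-b'}}&\lesssim\Big(\sum_\Omega\la\Omega\ra^{-2b'}\|\cM_\Omega\|^2\Big)^{1/2}\prod_i\|F_i\|_{\cH^b}.\label{time}
\end{align}
The first bound is standard \cite{Gi}. Its proof uses only the triangle inequality in $X$, as in \cite[Appendix A]{BCST}. The second follows from $\la\Omega\ra\lesssim\la\tau\ra\la\tau+\Omega\ra$. Taking norms of Fourier coefficients reduces the third to the scalar product laws $H^b\cdot H^b\subset H^b$ and $H^b\cdot H^{-b'}\subset H^{-b'}$.

If $\mu$ runs over the numbers $\pm(\lambda_m^2-\lambda_{m'}^2)$ with $m'\le qB$ and $m\le qA$, then $|\mu|\ge|m-m'|^2$ gives
\begin{equation}\label{etasum}
\Big(\sum_\mu\la\mu\ra^{-2b'}\eta_\mu(B)^2\Big)^{1/2}+\Big(\sum_{|\Omega|\lesssim A^2}\la\Omega\ra^{-2b'}\Big)^{1/2}\lesssim A^{5\theta}.
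\end{equation}

\section{Key induction steps}\label{sec:ind}

\subsection{Atoms and vertices}

\begin{definition}\label{def:adm}
An \emph{admissible family} at scale $K$ consists of $\mathcal B_{<K}$-measurable compact sets $\sP_K^k$, $0\le k\le k_0$, possibly empty, of real-polynomial maps $Y:\mathbf P_KL^2\to H_K$. These maps are the \emph{atoms} of scale $K$ and \emph{height} $k$. We require the following.
\begin{itemize}
\item Atoms of height $0$ are block diagonal linear maps.
\item Atoms of height $k_0$ are constants $z\in\mathbf P_KL^2$ with $\|z\|\le K^{-s}$.
\item For $k<k_0$, the atoms have degree at most $3^k$, take values in $\Pi_{3^kK}L^2$, and satisfy $\E_KY(g_K)=0$. Their derivatives satisfy
\begin{equation}\label{A1}
\big(\E_K[\{DY(g_K):Y\in\sP_K^k\}]_K^2\big)^{1/2}\le2q^2K^{-a}.
\end{equation}
\item For $0<k<k_0$, with suprema over $\sP_K^k$,
\begin{equation}\label{A2}
\big(\E_K\sup\|DY(g_K)\|_\sharp^2\big)^{1/2}\le K^{5/12-a},\qquad \sup\|\E_KDY(g_K)\|_\natural\le K^{5/6-a}.
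\end{equation}
\end{itemize}
\end{definition}

All moments of a Gaussian polynomial of bounded degree with values in a seminormed space are comparable \cite[\S3.2]{LT}. We apply this to the family $(DY)_Y$. It shows that \eqref{A1} and \eqref{A2} hold for all conditional moments, with deterministic constants. In probabilistic estimates, an atom of scale $K$ is always evaluated at $g_K$.

A \emph{pairing} is a pair of atoms of height $0$ and equal scale. We let $Y\diamond Y'=Y\otimes Y'-\E_K(Y\otimes Y')$ for a pairing of scale $K$, and $Y\diamond Y'=Y\otimes Y'$ otherwise. A factor is conjugated when it goes into an antilinear slot. For a trilinear $\cM$, we obtain $\cM^\diamond(Y_1,Y_2,Y_3)$ from $\cM(Y_1,Y_2,Y_3)$ by subtracting, for each pairing, the term in which this pair is replaced by its expectation.

Consider three atoms $Y_i$ of scales $K_i$, and integers $\nu,\mu$ with $\nu\mu=0$. Put
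\begin{gather*}
A=\max(K_2,K_3),\quad B=\min(K_2,K_3),\quad L=(K_1A)^{1/3},\\
W=Q_\mu(Y_3\diamond Y_2),\quad \eta=\eta_\nu(K_1)\eta_\mu(B).
\end{gather*}
Let $\sW_A$ be the set of all potentials $W/\eta_\mu(B)$ with a given $A$. The \emph{vertices} of scale $K=\max K_i$ are
\[
\mathbf R=\cR_\Omega^\diamond(Y_1,Y_2,Y_3),\qquad
\mathbf S=\eta^{-1}\big((\cS_{\nu,\mu}^L)^\diamond(Y_1,Y_2,Y_3)-\cT_\nu(m_LW)h\big).
\]
The vertex $\mathbf S$ is defined only when $K_1\le A$. In it, $h=0$ if $K_1=K$. If $K_1<K$, then $h$ is the second term of any splitting $Y_1(g_{K_1})=y'+h$ as in Proposition~\ref{prop:lin} below.

We regard a vertex as a polynomial in $g\in\mathbf P_KL^2$, the atoms of lower scale being evaluated. If $K_i=K$, let $\cL_i$ be the operator on $H_K$ obtained from the vertex by leaving slot $i$ free and putting the $\diamond$-product of the other two atoms in the other slots. For $\mathbf S$, this includes the factor $\eta^{-1}$ and the term with $h$. Then, for $\mathbf V\in\{\mathbf R,\mathbf S\}$,
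\begin{equation}\label{leib}
D\mathbf V=\sum_{i:K_i=K}\cL_i\,DY_i,\qquad\text{and}\qquad \mathbf V=\cL_iY_i\ \text{ if $Y_i$ has positive height}.
\end{equation}

\subsection{Key estimates}
The next four propositions are proved in Sections \ref{sec:dev} and \ref{sec:op}. They hold for any admissible families, with constants that do not depend on the families. Suprema run over all atoms of the given scales and over all splittings.

\begin{proposition}\label{prop:lin}
For atoms of scale $B$ we have $\sup\|Y\|\lap B^{1-a}$ and $\sup\|\Pi_{B^{1/3}}Y\|\lap B^{-s}$. For those of positive height, $\sup\|Y\|\lap B^{2/3-a}$.

For each $K\ge B$ there are a compact set $\mathsf A_{B,K}\subset H_B$ and a number $r$, both $\mathcal B_{\le B}$-measurable, with
\[
[\mathsf A_{B,K}]_{\mathcal Q_{B,K},K}\lap_KB^{-a},\qquad r\lap_KB^{-s},
\]
such that every value $Y(g_B)$ splits as $y'+h$ with $y'\in\mathsf A_{B,K}$ and $h\in r\sB_B$.
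\end{proposition}

\begin{proposition}\label{prop:pot}
For $K\ge A$ we have $[\sW_A]_{\cV_K,A}\lap_KA^{-\kappa}$. Let $K_1\le A$, let $V$ run over $\sW_A$, and let $Y_1$ run over $\sP_{K_1}^k$. Then
\begin{gather}
\sup\|\e^{\Delta/L^2}V\|_{H^{1/2}}\lap K_1^{1/3}A^{-\kappa},\label{low}\\
\sup\|\cT_\nu(m_LV)h\|_{H^s}+\sup\|(1-\Pi_{3^{k+1}K_1})\cT_\nu(\e^{\Delta/L^2}V)Y_1\|_{H^s}\lap\eta_\nu(K_1)A^{-\kappa}.\label{err}
\end{gather}
\end{proposition}

\begin{proposition}\label{prop:op}
The operators $\cL_i$ of the vertices of scale $K$ satisfy $\sup\|\cL_i\|_\sharp\lap K^{5/12}$. For $\mathbf S$ we have $[\{\cL_i\}]_K\lap K^{-\kappa}$. For $\mathbf R$ we have $[\{\cL_i\}]_K\lap_K(\max_{j\ne i}K_j)^{-\kappa}$. If no constant atom of scale $K$ occurs, then $\sup\|\E_K\cL_i\|_\natural\lap K^{5/6}$.
\end{proposition}

\begin{proposition}\label{prop:mean}
The vertices $\mathbf V$ of scale $K$ that contain no constant atom of scale $K$ satisfy $\sup\|\E_K\mathbf V\|_{H^s}\lap1$.
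\end{proposition}

\subsection{Construction of the atoms}
Suppose that the families of scales below $K$ have been constructed. We replace each set below by its closure, so that all are random compact subsets of finite-dimensional spaces.

\smallskip\noindent\textbf{Step 1: gauges.} Consider the deterministic set
\[
\mathsf V_K=\{V:\ \|V\|_{\cV_K}\le1,\ \|V\|_{H^{1/2}}\le K^{1/3}\}.
\]
By Lemmas \ref{lem:noise} and \ref{lem:ent}(2), the compressions to $H_K$ satisfy $[\cT_\nu(\mathsf V_K)]_K\lap1$. Take the union of the following sets of block diagonal operators on $H_K$:
\begin{itemize}
\item the projectors $\Pi_N$;
\item the multipliers $\sum\vartheta_n\pi_n$ with $|\vartheta_n|\le\la n\ra^{-1/4}$;
\item the set $\cT_0(\mathsf V_K)$, divided by $[\cT_0(\mathsf V_K)]_K$;
\item for each $A<K$, the set $\cT_0(\sW_A)$, divided by $A^{-\kappa}+[\sW_A]_{\cV_A,A}$.
\end{itemize}
In the second set, the frequencies $n\sim M$ contribute $\lesssim M^{-1/4}\Theta(M)$ to the entropy norm, and this is summable over dyadic $M\lesssim K$. So the union has bounded entropy norm. Multiply it by a constant $c_0>0$, independent of $K$, so that this norm is at most $\frac12$. Let $\sG_K$ be the set of all finite products of its elements, including the identity. Then $\sG_K$ is a semigroup and $[\sG_K]_K\le2$. We set
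\[
\sP_K^0=K^{\alpha-a}\,\sG_K(1-\Delta)^{-\alpha/2},\qquad \sP_K^{k_0}=\{z\in\mathbf P_KL^2:\|z\|\le K^{-s}\}.
\]

\noindent\textbf{Step 2: positive heights.} Let $0<k<k_0$, and suppose that the lower heights have been constructed. Let $\mathsf E_K^k$ consist of
\begin{itemize}
\item the polynomials $\mathbf V-\E_K\mathbf V$, where $\mathbf V$ is a vertex of scale $K$ whose atoms of scale $K$ have height less than $k$;
\item the polynomials $\Pi_{3^kK}\cT_\nu(V)Y$ with $\nu\neq0$, $Y\in\sP_K^{k-1}$ and $V\in\mathsf V_K\cup\bigcup_{A<K}\sW_A$.
\end{itemize}
Put $\sP_K^k=Z_{K,k}^{-1}\sG_K\mathsf E_K^k$, where $Z_{K,k}\ge1$ is the least number for which \eqref{A1} and \eqref{A2} hold. It is $\mathcal B_{<K}$-measurable, and the resulting family is admissible. This normalization keeps random constants from accumulating along the induction.

\begin{proposition}[Key induction proposition]\label{prop:key}
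We have $Z_{K,k}\lap1$.
\end{proposition}

\begin{proof}
By \eqref{leib}, the derivative of an element of $\sG_K\mathsf E_K^k$ is a sum of at most three terms $U\cL\,DY$. Here $U\in\sG_K$, the atom $Y$ has height less than $k$, and $\cL$ is either as in Proposition~\ref{prop:op} or of the form $\Pi_{3^kK}\cT_\nu(V)$. Operators of the last kind have $\lap1$ nonzero blocks, none of them diagonal. By Proposition~\ref{prop:pot} and Step 1 they form a set of entropy norm $\lap1$. So in all cases
\[
[\{\cL\}]_K\lap1,\qquad \sup\|\cL\|_\sharp\lap K^{5/12},\qquad \sup\|\E_K\cL\|_\natural\lap K^{5/6}.
\]
Submultiplicativity gives \eqref{A1} up to a factor $\lap1$. If $Y$ has height $0$, then $DY$ is block diagonal and independent of $g$, and \eqref{A2} follows in the same sense. If $Y$ has positive height, we use \eqref{sharp} and the bound \eqref{A2} for $Y$.
\end{proof}

Fix $p_k=2^{k_0-k+1}$. Let $R\ge1$ be the least number such that each estimate $X\lap_KY$ of Propositions \ref{prop:lin}--\ref{prop:key} holds in the form
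\[
X+(\E_KX^{p_0})^{1/p_0}\le RK^\theta Y .
\]
There are $K^{O(1)}$ estimates at each scale, so $R$ has moments of all orders. The rest of this section is deterministic.

\subsection{The trilinear estimate}
Let $\mathcal Y_K^k$ be the complex span of $\sP_K^k$, normed as a quotient of $\ell^1(\sP_K^k)$. Let $\PP_K$ be the average of the standard Gaussian measure on $\mathbf P_KL^2$ and the Dirac mass at $g_K$. Define
\[
\mathsf w_{K,k}=K^{\alpha-a-(k+1)\delta}\ge K^\delta\quad(k<k_0),\qquad \mathsf w_{K,k_0}=1,\qquad r_{K,k}=\max(K^{1-ck},K^{-s}).
\]
The Banach space $\cX$ consists of the families $x=(x_K^k)$ with finite norm
\[
\|x\|=\sum_{K,k}\Big(\mathsf w_{K,k}\|x_K^k\|_{\cH^b(\mathcal Y_K^k)}+r_{K,k}^{-1}\|x_K^k\|_{L^{p_k}(\PP_K;\cH^b(L^2))}\Big).
\]
For $k=k_0$ both terms equal $K^s\|x_K^{k_0}\|_{\cH^b(L^2)}$. We call these components the \emph{remainder}. The \emph{value} of $x$ is $\sum_{K,k}x_K^k(t)(g_K)$.

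Let $\widehat\cX$ be the same space with $\ell^1(\sP_K^k)$ in place of $\mathcal Y_K^k$ in the first term. The natural map $\mathbf p:\widehat\cX\to\cX$ is a contraction, and every $x$ has a preimage of norm at most $2\|x\|$. We need $\widehat\cX$ because $h$ does not depend linearly on $Y_1$.

Fix one splitting for each atom and each larger scale. We define a trilinear map $\mathbf F$ on $\widehat\cX$, antilinear in the second argument, by its values on atoms. Put $W^\flat=W$ if $A<K_1$, and $W^\flat=\e^{\Delta/L^2}W$ otherwise. In $W^\flat$ \emph{all atoms are evaluated}, so it does not depend on the variable $g$. Set
\begin{equation}\label{F}
\mathbf F=\sum_\Omega\e^{it\Omega}\mathbf R+2\sum_{\nu\mu=0}\e^{it(\nu-\mu)}\Big(\cT_\nu(W^\flat)Y_1+\mathbf 1_{K_1\le A}\big(\eta\mathbf S+\cT_\nu(m_LW)h\big)\Big)+\mathbf C .
\end{equation}
The term $\mathbf C$ adds back everything subtracted by the operations $\diamond$, but with the expectation of each pairing replaced by its average over $SO(3)$. In $W$ this average contributes nothing. In the other terms, by Schur's lemma, it acts on the third atom by a multiplier $\sum\vartheta_n\pi_n$, and the time phase is trivial. For a pairing of scale $K'$ this multiplier is supported in $n\le K'$, and $|\vartheta_n|\lap K'^{1-2a}$ by \eqref{blockop}.

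The terms of \eqref{F} are assigned to components as follows.
\begin{itemize}
\item The \emph{gauge terms} $\cT_0(W^\flat)Y_1$ and $\mathbf C$ go to the component of the atom on which they act.
\item The \emph{vertex terms} are $\mathbf R$, $\mathbf S$ and $\mathbf T=\Pi_{3^{k+1}K_1}\cT_\nu(W^\flat)Y_1$ with $\nu\ne0$. Each has a \emph{leading atom}, whose scale and height we call $K$ and $k$. For $\mathbf T$ it is $Y_1$. For $\mathbf R$ and $\mathbf S$ it is the first atom of greatest height among those of greatest scale. If $k\le k_0-2$, the centered part goes to the component $(K,k+1)$ and the mean goes to the remainder. Otherwise the value at $g_K$ goes to the remainder.
\item The values of the two remaining terms, which are those of \eqref{err}, go to the remainder.
\end{itemize}
A function $f$ sent to the remainder is distributed as $(\mathbf P_{K'}f)_{K'}$.

\begin{proposition}\label{prop:tri}
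We have $\|\mathcal I_T\mathbf F(\hat x_1,\hat x_2,\hat x_3)\|_\cX\lesssim R^CT^\theta\prod\|\hat x_i\|_{\widehat\cX}$. Except for the gauge terms, the part with $\max K_i=K_*$ gains a further factor $K_*^{-\delta/2}$.
\end{proposition}

\begin{proof}
We may fix the scales and heights of the three arguments. We use \eqref{duh}--\eqref{etasum} throughout, and omit powers of $R$.

\smallskip\noindent$\bullet$ \textbf{Gauge terms.} If $A\ge K_1$, Proposition~\ref{prop:pot} gives $W^\flat\in C\eta_\mu(B)A^{\theta-\kappa}\mathsf V_{K_1}$. If $A<K_1$, we use its first bound with $K=A$. In both cases $\cT_0(W^\flat)$ is an element of $\sG_{K_1}$ times a factor $O(\eta_\mu(B)A^{2\theta-\kappa})$. The sum over $\mu$ costs only $A^{5\theta}$. The multipliers in $\mathbf C$ are bounded multiples of gauges. The sets of atoms are stable under gauges, and gauges are contractions independent of $g$. So both parts of the norm are bounded.

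\smallskip\noindent$\bullet$ \textbf{First part of the norm, means and errors.} If $k\le k_0-2$, the centered part of a vertex term is an atom times a factor $O(Z_{K,k+1})$. The mean is controlled by Proposition~\ref{prop:mean}. The losses $K^{C\theta}$ are absorbed by $\mathsf w_{K,k+1}/\mathsf w_{K,k}=K^{-\delta}$ and by $\mathsf w_{K,k}^{-1}\le K^{-\delta}$. The case $K_*>K$ occurs only for $\mathbf T$, and then $W^\flat$ provides a factor $K_*^{-\kappa}$. The two error terms are controlled by \eqref{err}.

\smallskip\noindent$\bullet$ \textbf{The $L^2$ size of the vertex terms.} It remains to bound the sum of the vertex terms in $L^{p_{k+1}}(\PP_K;\cH^{-b'}(L^2))$ by $K_*^{-\delta/2}r_{K,k+1}$. This controls the second part of the norm. It also controls the values sent to the remainder, since then $r_{K,k+1}=K^{-s}$. For $k=0$ the bound follows from the previous step and Proposition~\ref{prop:lin}.

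Let $k\ge1$, and let $f$ be the leading component, viewed as a polynomial. By \eqref{leib} the sum has the form $\sum\e^{it\Omega}\cL_\Omega f$, with $\cL_\Omega$ bilinear in the other two arguments. We estimate it for fixed $g$ and then use H\"older's inequality in $g$.

For $\mathbf S$, and whenever one of the other two scales is at least $K^{1/100}$, Propositions \ref{prop:pot} and \ref{prop:op} gain a factor $K_*^{C\theta-\kappa/100}\le K_*^{-2c}$. This suffices, since $r_{K,k}\le K^cr_{K,k+1}$.

In the remaining cases the term is $\mathbf R$ or $\mathbf T$, and both other scales are at most $K'=K^{1/100}$. We may assume that $K$ is large. The part $\Pi_{K^{1/3}}f$ vanishes if $k=k_0$. Otherwise it has size $K^{\theta-\delta-s}$ by Proposition~\ref{prop:lin}, which is acceptable. For $n'>K^{1/3}$, a block $\pi_n\cL_\Omega\pi_{n'}$ vanishes unless $|n-n'|\lesssim K'$. Given $(n,n')$, only $O(K'^2)$ values of $\Omega$ occur. All of them satisfy $|\Omega|\gtrsim K^{1/3}$: in a linear slot because $n\ne n'$, and in the antilinear slot because $|\Omega|\sim n^2$. Applying the second bound of \eqref{duh} to each block, we gain $K^{C\theta}K'^3K^{-b'/3}\le K^{-2c}$.
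\end{proof}

\subsection{Proof of Theorem \ref{thm:precise}}\

\smallskip\noindent$\bullet$ \textbf{Step 1: solving the system.} Let $x_0\in\cX$ have the height $0$ components $g\mapsto(1-\Delta)^{-\alpha/2}g$, and no others. Then $\|x_0\|\lesssim R$, and $\Pi_Nx_0\to x_0$ because $c_0\Pi_N\in\sG_K$. Let $\mathbf F^N$ be obtained from $\mathbf F$ by applying $\Pi_N$ to all terms except the gauge terms. This changes only terms with $qK_*>N$. So $\mathcal I_T\mathbf F^N\to\mathcal I_T\mathbf F$ in norm, by Proposition~\ref{prop:tri}. Consider the three equations
\begin{equation}\label{sys}
\mathbf p\hat x=x_0+\mathcal I_T\mathbf F(\hat x),\qquad \mathbf p\hat x=\Pi_Nx_0+\mathcal I_T\mathbf F(\hat x),\qquad \mathbf p\hat x=\Pi_Nx_0+\mathcal I_T\mathbf F^N(\hat x).
\end{equation}
Take $T=(CR)^{-C}$ so that the cubic maps are $\frac14$-Lipschitz on the ball of radius $10\|x_0\|$. This time has the stated tail.

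Given an approximate solution with residual $r$, add to it a preimage of $r$ of norm at most $2\|r\|$. The new residual has norm at most $\frac12\|r\|$. Iterating, we find a solution within distance $4\|r\|$. Starting from $0$ gives a solution $\hat x$ of the first equation. Starting from $\hat x$ gives, for large $N$, solutions $\hat x_N$ and $\hat x^N$ of the other two, and both tend to $\hat x$.

\smallskip\noindent$\bullet$ \textbf{Step 2: unitarity.} For each of these solutions, the gauge terms act on the components of scale $K$ by a block diagonal operator $\mathbf H_K(t)$. It is self-adjoint. Indeed, the total potential is real, since the cutoff is symmetric in $(K_2,K_3)$. The total multiplier in $\mathbf C$ is real, since the $SO(3)$ average of $\E(x_{K'}^0\otimes\overline{x_{K'}^0})$ is a nonnegative scalar on each $E_n$.

On $[-T,T]$ the matrix $x_K^0(t)$ solves $i\partial_tx_K^0=\mathbf H_Kx_K^0$. The product rule holds in $H^b$, so $(x_K^0)^*x_K^0$ is constant. Hence $x_K^0(t)$ is a block diagonal unitary operator times $x_K^0(0)$. Its covariance is therefore $SO(3)$-invariant, and $\mathbf C$ restores exactly what was subtracted. Consequently, if we keep only finitely many scales, the value of $\mathbf F$ on $[-T,T]$ is the right side of \eqref{eqv}, with $v$ the value of the truncated family. The same is true after applying $\Pi_M$ to all components.

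\smallskip\noindent$\bullet$ \textbf{Step 3: identification.} For $\hat x^N$, the part of each component above frequency $N$ solves $i\partial_ty=\mathbf H_Ky$ with zero data, so it vanishes on $[-T,T]$. By Step 2, the value of $\mathbf p\hat x^N$ is $\e^{it(1-\Delta)}\Pi_N\Phi_N(t)\phi$.

For $\hat x_N$, the components with $K>qN$ and $k<k_0$ vanish on $[-T,T]$. This follows in the same way by induction on $k$, since a vertex term is linear in its leading component. So the value is the restriction of an element of $\cH^b(H^s)$. As $H^s\subset L^3$, Step 2 shows that it solves \eqref{eqv}. Solutions are unique in the Bourgain space $X^{s,b}$ for $s>\frac14$ and $b>\frac12$ \cite{BGT2}. Hence the value is $\e^{it(1-\Delta)}u_N$.

\smallskip\noindent$\bullet$ \textbf{Step 4: convergence.} Let $\e^{it(1-\Delta)}\psi$ be the sum of the values of the height $0$ components of $\mathbf p\hat x$. Let $\e^{it(1-\Delta)}w$ be the sum of the others. By Proposition~\ref{prop:lin}, the sum of the values of positive height is a bounded map from $\cX$ to $C_tH^{\sigma_0}$, where $\sigma_0=\min(\alpha-a,s)>\max(0,\alpha-1)$. So these parts of the approximations converge to $w$.

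The height $0$ parts converge uniformly on each $E_n$, and there they have norm at most $\|\pi_n\phi\|$. Hence they converge to $\psi$ in $C_tH^\sigma$ for all $\sigma<\alpha-1$. The part $(1-\Pi_N)\Phi_N(t)\phi$ evolves linearly and tends to $0$.

Finally, apply $\Pi_M$ to the components of $\hat x$ with $qK>M$, using $c_0\Pi_M\in\sG_K$. The resulting elements tend to $\hat x$ in $\widehat\cX$. Step 2 and the continuity of $\mathcal I_T\mathbf F$ now give \eqref{sense}. This proves Theorems \ref{thm:precise} and \ref{thm:main}.\qed

\section{Large deviation estimates for the atoms}\label{sec:dev}

We use two facts about polynomials $F,F'$ of a standard complex Gaussian vector $g$. Let $g'$ be an independent copy of $g$, let $g^t=tg+\sqrt{1-t^2}g'$, and let $\partial_j$ be the derivatives in real orthonormal coordinates. Pisier's inequality \cite[Theorem 2.2]{Pi}, which holds for any seminorm, and the Gaussian covariance identity read
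\begin{gather}
\|F-\E F\|_{L^p}\le\tfrac\pi2\|DF(g)g'\|_{L^p},\label{pisier}\\
\E(F\otimes F')-\E F\otimes\E F'=\frac12\int_0^1\E\sum_j\partial_jF(g^t)\otimes\partial_jF'(g)\,dt.\label{cov}
\end{gather}

\subsection{Linear estimates}

\begin{lemma}\label{lem:one}
Let $\Psi$ be $K$-tame on $H_K$, and let $\sS$ be a fixed bounded set of operators from $\mathbf P_KL^2$ to $H_K$. Then
\begin{equation}\label{list}
\|\Psi(\sS g)\|_{L^p}\lesssim_p[\sS]_K\big(\E\Psi(G_K)+K^{1/3}\Psi(\sB_K)\big).
\end{equation}
Moreover, conditionally on $\mathcal B_{<K}$, the set of values of the atoms of scale $K$ satisfies
\begin{equation}\label{one}
\|\Psi(\{Y(g_K)\})\|_{L^p}\lesssim_pK^{-a}\E\Psi(G_K)+K^{-s}\Psi(\sB_K).
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{list} we may assume that $\sS$ is a list $(X_i)$. Let $m=\E\Psi(G_K)$ and $\mathsf C=\{y:\Psi(\{y\})\le2m\}$. The vector $X_ig/\|X_i\|$ has smaller covariance than $G_K$, so it lies in $\mathsf C$ with probability at least $\frac12$. By Gaussian concentration, its distance $\delta_i$ to $\mathsf C$ exceeds $t$ with probability at most $\e^{-t^2/2}$. Since $\sum\e^{-p_i}\le1$, the variable $\zeta=\max_i\delta_i/(1+\sqrt{p_i})$ has bounded moments. Thus
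\[
X_ig=\|X_i\|y_i+h_i,\qquad y_i\in\mathsf C,\qquad \|h_i\|\le\zeta K^{1/3}.
\]
Tameness gives $\Psi(\{\|X_i\|y_i\}_i)\le2m$, and \eqref{list} follows.

For \eqref{one}, the constant atoms lie in $K^{-s}\sB_K$. To the others we apply \eqref{pisier}, with the seminorm $(y_Y)_Y\mapsto\Psi(\{y_Y\})$, and then \eqref{list} and \eqref{A1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
The first two bounds are cases of \eqref{one}. For the splitting, apply \eqref{one} and Lemma~\ref{lem:Q}(1) to the tame function
\[
\Psi(\sS)=\inf\big\{B^a[\mathsf A]_{\mathcal Q_{B,K},K}+B^sr:\ \sS\subset\mathsf A+r\sB_B\big\}.
\]
A near minimizer can be chosen measurably among rational polytopes and rational radii.

For heights $0<k<k_0$ we use \eqref{pisier}. Fix $g$, and let $\sS=\{K^aDY(g)\}$. For $X\in\sS$,
\[
\|Xg'\|^2\le\|X\|_{\HS}^2+\sup_{X'\in\sS^*\sS}\big|\la X'g',g'\ra-\E\la X'g',g'\ra\big| .
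\]
The first term is $\lap K^{4/3}$ by \eqref{A2} and \eqref{sharp}. On a list $(X_i)$, the centered quadratic form is at most $\zeta'\|X_i\|K(1+\sqrt{p_i})\le\zeta'K^{4/3}$, where $\zeta'$ has bounded moments. This follows from Bernstein's inequality for Gaussian quadratic forms if $p_i\le K^2$, and is trivial otherwise. Since $[\sS^*\sS]_K\le[\sS]_K^2$, we get $\sup\|Y\|\lap K^{2/3-a}$.
\end{proof}

\subsection{Bilinear estimates}
For $A\ge B$, denote by $\Gamma_{mm'}$ the blocks of $\Gamma\in H_A\otimes H_B$, and let
\[
\sD=\sD_{A,B}=\Big\{\Gamma:\ \|\Gamma\|\le(AB)^{-1/3},\ \ \sum_m\|\Gamma_{mm}\|\le(AB)^{-1/3}+A^{-1/2}\Big\}.
\]
The next lemma reduces every bilinear estimate for atoms to the following four \emph{model sets}:
\begin{align*}
&\text{(GG)}\ \ (AB)^{-2/3}\,G_A\otimes G'_B, &&\text{(GB)}\ \ A^{-2/3}B^{-1/3}\,G_A\otimes\sB_B,\\
&\text{(BG)}\ \ A^{-1/3}B^{-2/3}\,\sB_A\otimes G_B, &&\text{(D)}\ \ \sD .
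\end{align*}

\begin{lemma}\label{lem:two}
Let $\Psi$ be $A$-tame on $H_A\otimes H_B$, with expectation at most $1$ on each model set. Let $Y$ and $Y'$ run over the atoms of scales $A$ and $B$. Then
\[
\|\Psi(\{Y\diamond Y'\})\|_{L^p}\lesssim_p(AB)^{-\kappa}.
\]
If $A=B$, then $\E_A(Y\diamond Y')\in CA^{-2\kappa}\sD$.
\end{lemma}

\begin{proof}
Note that $(AB)^{-1/3}\sB_A\otimes\sB_B\subset\sD$. If $A>B$, apply \eqref{one} to the first factor, conditionally on $\mathcal B_{<A}$. Then fix $G_A$ and apply \eqref{one} to the second factor.

Let $A=B=K$, and apply \eqref{pisier} to $Y\otimes Y'$. Its derivative is $DY(g)g'\otimes Y'(g)+Y(g)\otimes DY'(g)g'$. For fixed $g$, apply \eqref{list} in $g'$. Then use H\"older's inequality, \eqref{A1}, and \eqref{one} for the other factor. This bounds the centered part.

It remains to prove the last claim. It is clear for a pairing, or if one atom is constant. Otherwise one atom, say $Y'$, has height strictly between $0$ and $k_0$. The integrand in \eqref{cov} is the tensor of $DY(g^t)DY'(g)^*$. By \eqref{A1}, \eqref{A2} and \eqref{sharp},
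\begin{equation}\label{Gamma}
\big\|\sup\|DY(g^t)DY'(g)^*\|_{\HS}\big\|_{L^p}\lesssim_pK^{2/3-2a}=K^{-2\kappa}K^{-2/3}.
\end{equation}
The sum of the norms of the diagonal blocks of the covariance is $\lesssim K^{5/6-2a}=K^{-2\kappa}K^{-1/2}$. If both heights are positive, this follows from $\|\cL\cL'\|_\natural\le\|\cL\|_\sharp\|\cL'\|_\sharp$. If $Y$ has height $0$, then $DY$ is constant and block diagonal, and we use the second bound in \eqref{A2}.
\end{proof}

\section{Estimates for potentials and operators}\label{sec:op}

\subsection{Proof of Proposition \ref{prop:pot}}
Let $Q=Q_\mu/\eta_\mu(B)$. By \eqref{adj} we may assume that its first argument has the larger scale. We claim also that each $V\in\sW_A$ can be written as $V_1+V_2+V_3$ with, uniformly in $V$,
\begin{equation}\label{three}
A^{1/3}\big(\|V_1\|_{\cV_A}+\|V_1\|_{H^{-1/2}}\big)+\|V_2\|_{H^{1/2}}+A^{2/3}\|V_3\|_{H^{-1/2}}\lap A^{-\kappa}.
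\end{equation}
The infimum of the left side is a norm of $V$. By Lemma~\ref{lem:two}, it suffices to show that this norm and $[\,\cdot\,]_{\cV_K,A}$ are $\lap1$ on the images of the model sets.

\smallskip\noindent(GG) Given $G_B'$, the potential $Q(G_A,G_B')$ is Gaussian. By Lemmas \ref{lem:Q}(1) and \ref{lem:noise}, its norms in $\cV_K$ and $H^{-1/2}$ are $\lap B$. Since $B(AB)^{-2/3}\le A^{-1/3}$, we get a term of type $V_1$.

\smallskip\noindent(GB), (BG) By Lemma~\ref{lem:Q}(1), the images lie in balls of $H^{1/2}$ of radii $\lap(B/A)^{1/6}$ and $\lap(B/A)^{1/3}$. They are of type $V_2$. Their entropy norm is $\lap1$ by Lemmas \ref{lem:noise} and \ref{lem:ent}(2).

\smallskip\noindent(D) Let $\omega(\ell)=\min(\la\ell\ra,A^{4/3}/\la\ell\ra)$. If $\min(m,m')\le qB$, then \eqref{c1} gives
\[
\omega(\ell)c_\ell(m,m')\lesssim A^{2/3}B^{1/2}+A^{1/3}B\lesssim(AB)^{2/3}.
\]
If $m=m'$, then \eqref{c2} also gives $\omega(\ell)c_\ell\lesssim A$. Summing over the blocks, of which there are $\lap1$ when $\mu\ne0$, we obtain
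\[
\sum_\ell\omega(\ell)\|\pi_\ell Q(\Gamma)\|^2\lap1\qquad(\Gamma\in\sD).
\]
So $Q(\Gamma)$ is of the form $V_2+V_3$, and $\|Q(\Gamma)\|_{H^{1/2}}\lap A^{1/3}$. By \eqref{blockop}, $\|Q(\Gamma)\|_{\cV_K}\lap1$. Lemmas \ref{lem:noise} and \ref{lem:ent}(2) now bound the entropy norm.

\smallskip
This proves the first assertion and \eqref{three}. The bound \eqref{low} follows, because $\e^{\Delta/L^2}$ maps $H^{-1/2}$ to $H^{1/2}$ with norm $O(L)$. Next, $m_L$ maps $H^{1/2}$ to $H^{-1/2}$ with norm $O(L^{-1})$, and $L\le A^{2/3}$. Therefore
\begin{equation}\label{high}
\|m_L(V_2+V_3)\|_{H^{-1/2}}\lap A^{-\kappa}L^{-1},\qquad \|m_L\E_AV\|_{H^{-1/2}}\lap A^{-\kappa}L^{-1}.
\end{equation}
In the second bound we assume that no constant atom of scale $A$ occurs. Then $\E_AV=0$ if $A>B$, while if $A=B$ the last claim of Lemma~\ref{lem:two} puts us in case (D).

We turn to \eqref{err}. Let $\eta_\nu=\eta_\nu(K_1)$ and $N_0=K_1\eta_\nu^2$. All output frequencies are $O(N_0)$. So a vector $h\in H_{K_1}$ of norm $\lap K_1^{-s}$ contributes $\lap(N_0/K_1)^sA^{-\kappa}\le\eta_\nu A^{-\kappa}$. This treats the first term, and the part $h$ of a splitting $Y_1=y'+h$ in the second.

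In the second term the output frequency is at least three times that of $Y_1$, and it is comparable to $N_0$. So only frequencies $\gtrsim N_0$ of the potential contribute. By \eqref{adj} and \eqref{low}, the part $y'$ contributes
\[
\lap N_0^s\cdot\eta_\nu K_1^{1-a}\cdot N_0^{-1}K_1^{1/3}A^{-\kappa}\le\eta_\nu A^{-\kappa}.
\]
This completes the proof.\qed

\subsection{Proof of Proposition \ref{prop:op} for $\mathbf R$}\label{ss:R}
We relabel the slots so that the free slot is $1$, and slots $2$ and $3$ have scales $A\ge B$. Write $\cL(\Gamma)$ for the operator obtained by inserting $\Gamma$ in slots $2,3$. Again it suffices to consider the model sets.

\smallskip\noindent$\bullet$ \textbf{Entropy norm.} We first show that
\begin{equation}\label{F1}
\|\cR_\Omega\|_I^2\lap AB\qquad\text{for }I=\{0\},\ \{1\},\ \{0,2\},\ \{0,3\}.
\end{equation}
For the last two sets this follows from \eqref{flat} and Lemma~\ref{lem:count}(1). For $I=\{0\}$ we fix $n_0$ and sum $\|\cM_\bn\|_{\HS}^2/d_0$ over $\lap B$ quadruples. If $n_0\ge A$, then $n_1\lesssim n_0$ and each term is $\lap(AB)^{1/2}$. If $n_0<A$, then $n_1\lesssim A$ and each term is $\lap AB^{1/2}\la\mathfrak d\ra^{-1/2}$ by \eqref{HS}. By Lemma~\ref{lem:count}(2), each value of $\mathfrak d$ occurs $\lap1$ times, so the sum is $\lap AB$. The case $I=\{1\}$ is symmetric.

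By \eqref{NCK} and \eqref{F1}, $\|\cL(\Gamma)\|\lap(AB)^{1/2}$ both for $\Gamma=G_A\otimes G_B'$ and for the standard Gaussian $\Gamma$ of $H_A\otimes H_B$. This settles (GG). For the other three sets we use Lemma~\ref{lem:ent}(2), with
\[
m\lap(B/A)^{1/6}\ \text{ for (GB)},\qquad m\lap(A/B)^{1/6}\ \text{ for (BG)},\qquad m\lap(AB)^{1/6}\ \text{ for (D)}.
\]
This settles (GB). In the last two cases $m\lap K^{1/3}$, so it remains to bound the radius.

For (BG), apply Lemma~\ref{lem:flat} to the blocks with $n_0\ge n_1$, with $\beta\lap(AB)^{1/4}$. Exchange slots $0$ and $1$ for the other blocks. The radius is
\[
\lap(AB)^{1/4}B^{1/2}\cdot A^{-1/3}B^{-2/3}\le1 .
\]
For (D), \eqref{blockop} and Lemma~\ref{lem:count}(1) give
\begin{equation}\label{Dblocks}
\|\cL(\Gamma)\|^2\le\sum_{n_0,n_1}\|\pi_{n_0}\cL(\Gamma)\pi_{n_1}\|^2\lap(AB)^{1/2}\|\Gamma\|^2\le1 .
\end{equation}

\noindent$\bullet$ \textbf{The norm $\sharp$.} By \eqref{sharp} and Lemma~\ref{lem:count}(1), we must show $\sum_\bn\|\cM_\bn(\Gamma)\|_{S^4}^2\lap K^{5/6}$. For (D), the computation \eqref{Dblocks} gives the bound $K^{1/2}$.

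For $i=0,1$ let $\ell_i=\max(|n_i-n_3|,|n_{1-i}-n_2|)$, so that $d_i\lesssim B+\ell_i$. From $\|\cdot\|_{S^4}^2\le\|\cdot\|\,\|\cdot\|_{\HS}$, \eqref{NCK} and Lemma~\ref{lem:block},
\[
\|\cM_\bn(G_A\otimes G_B')\|_{S^4}^2\lap\Lambda\sum_{i=0,1}\big(d_i^{-1/2}+\la\ell_i\ra^{-1/2}\big)\lesssim(KAB)^{1/2}\sum_{i=0,1}\big(1+B^{1/2}\la\ell_i\ra^{-1/2}\big).
\]
By Lemma~\ref{lem:count}(1), the last sum adds up to $\lap A$ over the quadruples with a given $n_3$, and to $\lap B$ over those with a given $n_2$. So (GG) contributes $(KAB)^{1/2}(AB)^{-1/3}\le K^{5/6}$.

For the mixed sets we bound, in each block, the supremum over the unit ball by the Gaussian average. Then (GB) contributes $(KAB)^{1/2}A^{-1/3}B^{-2/3}$, and (BG) contributes $(KAB)^{1/2}A^{-2/3}B^{-1/3}$. Both are at most $K^{2/3}$.

\smallskip\noindent$\bullet$ \textbf{The norm $\natural$.} On the blocks with $n_0=n_1$, any entry determines the others up to $\lap1$ choices, by Lemma~\ref{lem:count}(3). So there are $\lap B$ such blocks, each of Hilbert--Schmidt norm $\lap K^{1/2}(AB)^{1/4}$. Thus (GG) contributes $K^{1/2}B(AB)^{-5/12}\le K^{2/3}$. By Cauchy--Schwarz, each of the other sets contributes
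\[
\lap B^{1/2}K^{1/2}(AB)^{1/4}(AB)^{-1/3}\le K^{5/6}.
\]
So $\sup\|\cL_i\|_\natural\lap K^{5/6}$, even before taking the expectation.\qed

\subsection{Proof of Proposition \ref{prop:op} for $\mathbf S$}
Here $A=K$ and $L=(K_1K)^{1/3}$. The factors $\eta_\nu,\eta_\mu$ that arise below cancel against $\eta^{-1}$, and we omit them.

\smallskip\noindent$\bullet$ \textbf{Case 1: the free slot is $1$.} Then $L=K^{2/3}$ and $\cL_1=\cT_\nu(m_LV)$ with $V\in\sW_K$. The entropy bound follows from Proposition~\ref{prop:pot}. Decompose $V$ as in \eqref{three}. The part $V_1$ gives $O(K)$ blocks of norm $\lap K^{-1/3}$, hence a $\sharp$-norm $\lap K^{1/2+1/4-1/3}=K^{5/12}$. By \eqref{high} and Lemma~\ref{lem:Q}(3), the rest of $\cL_1$, and also $\E_K\cL_1$, have Hilbert--Schmidt norm $\lap K^{1/3}$. We conclude by \eqref{sharp}.

\smallskip\noindent$\bullet$ \textbf{Case 2: the free slot is $2$ or $3$.} Let $y$ be the value of the other atom in $Q_\mu$, which has scale $B$. Let $y_1=Y_1-h$. By \eqref{adj}, up to a complex conjugation in the middle,
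\[
\cL_i=(Q_\nu^{y_1})^*\,m_L\,Q_{\pm\mu}^y-\cL',
\]
where $\cL'$ is present only if these two atoms form a pairing.

\emph{The pairing.} Its expectation is $B^{-2a}$ times a block diagonal operator, taken from a set of bounded entropy norm. It produces $O(B)$ blocks of $\cL'$, in distinct rows and columns. Since $\nu\mu=0$, the multiplier $m_L$ acts only on degrees at most $2B$. By \eqref{blockop},
\[
[\{\cL'\}]_K\lap B^{-1/3}\min(1,B^2/L^2)\le K^{-\kappa},\qquad \|\cL'\|_\sharp\lap B^{1/2}K^{1/4}B^{-1/3}\le K^{5/12}.
\]

\emph{Entropy of the product.} We use the splittings of Proposition~\ref{prop:lin}. The operator $m_L^{1/2}$ maps $H^{1/2}$ to $L^2$ with norm $O(L^{-1/2})$. By Lemmas \ref{lem:Q} and \ref{lem:ent}(2),
\begin{align*}
[\{m_L^{1/2}Q_\mu^{y'}:y'\in\mathsf A_{B,K}\}]_K&\lap B^{1-a}L^{-1/2},\\
[\{m_L^{1/2}Q_\mu^{z}:z\in B^{-s}\sB_B\}]_K&\lap B^{1/4-s}+B^{1-a}L^{-1/2}.
\end{align*}
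If $K_1<K$, then $y_1\in\mathsf A_{K_1,K}$; this is the reason for subtracting $h$. If $K_1=K$, then $K^{1/4-s}\le K^{1-a}L^{-1/2}$. In both cases the factor containing $y_1$ has entropy norm $\lap K_1^{1-a}L^{-1/2}$. So the products have entropy norm
\[
\lap K_1^{1-a}L^{-1/2}\big(1+B^{1-a}L^{-1/2}\big)\lesssim K^{-\kappa}.
\]

\emph{The norm $\sharp$ of the product.} Split both atoms. By Lemma~\ref{lem:Q}(2), each term in which at least one factor comes from a ball has Hilbert--Schmidt norm $\lap K^{1/3}$. Indeed, with one such factor we use the duality between $H^{1/2}$ and $H^{-1/2}$. With two, we get the bound $K_1^{1/2-s}B^{1/4-s}$.

For the remaining term, note that $\varpi_B^{-1}m_L$ maps $H^{1/2}$ to $L^2$ with norm $O(1+B^{1/2}/L)$. By the definition of the norms $\mathcal Q$, the rows and the columns contribute
\[
\lap K_1^{1/12}\big(1+K_1^{1/2}/L\big)B^{1/3}+B^{1/12}\big(1+B^{1/2}/L\big)K_1^{1/3}\lesssim K^{5/12}.
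\]

\emph{The norm $\natural$.} The term containing $h$ has Hilbert--Schmidt norm $\lap K^{1/3}$, so it is acceptable by \eqref{sharp}. What remains is the operator attached to $(\cS^L_{\nu,\mu})^\diamond$. On its blocks with $n_0=n_i$, any entry determines the others. So the last argument of \S\ref{ss:R} applies without change.\qed

\subsection{Proof of Proposition \ref{prop:mean}}
For $\mathbf S$ with $K_1<K$, the mean is $\eta^{-1}\cT_\nu(m_L\E_KW)(Y_1-h)$. By \eqref{adj} and \eqref{high}, its $L^2$ norm is $\lap K_1^{1/3}K^{-\kappa}L^{-1}=K^{-s}$. This suffices.

In the other cases the vertex is a multiple, of size at most one, of $\cM^\diamond(Y_1,Y_2,Y_3)$, where $\cM=\cR_\Omega$ or $\cM=\cS_{\nu,\mu}^L$. Choose a slot $i$ of scale $K$, with $i=1$ in the case of $\mathbf S$. Since $Y_i$ is centered, \eqref{cov} writes $\E_K(\cL_iY_i)$ as an average of terms $\cM(\Gamma_{ij},Y_l)$. Here $\{i,j,l\}=\{1,2,3\}$, the atom $Y_j$ has scale $K$, and $\Gamma_{ij}$ is the tensor of $\frac12DY_i(g^t)DY_j(g)^*$.

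If $(Y_i,Y_j)$ is a pairing, then $\Gamma_{ij}$ is its expectation, and this term cancels against the subtraction in $\cM^\diamond$. Otherwise $\sup\|\Gamma_{ij}\|\lap K^{-2/3-2\kappa}$ by \eqref{Gamma}.

Let $B$ be the scale of $Y_l$. The pairs $(n_i,n_j)$ and $(n_0,n_l)$ determine each other up to $\lap1$ choices. For $\cR_\Omega$ this is Lemma~\ref{lem:count}(1), and for $\cS^L_{\nu,\mu}$ it holds because $i=1$. Give the output the weight $\la n_0\ra^s$. Since $s>\frac14$, Lemma~\ref{lem:block} shows that Lemma~\ref{lem:flat} applies with $\beta\lap K^{s+1/4}B^{1/4}$. Together with \eqref{one}, this gives
\[
\sup\|\cM(\Gamma_{ij},Y_l)\|_{H^s}\lap K^{-2/3-2\kappa}K^{s+1/4}B^{1/4}\big(B^{1/2-a}+B^{-s}\big)\lesssim(B/K)^{1/12}.
\]
This completes the proof.\qed

\section{Invariance of the Gibbs measure}

We prove Theorem~\ref{thm:gibbs}. The flow $\Phi_N(t)$ preserves $\rho_N$, by Liouville's theorem and the conservation of mass and energy. Since $\rho_N\to\rho$ in total variation, $\Phi_N(t)_*\rho\to\rho$ in total variation as well.

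Fix $\sigma<0$. Say that a set $\Sigma$ is \emph{good up to time $t$} if $\Phi_N$ converges in $\rho$-measure on $\Sigma$, with values in $C([0,t];H^\sigma)$. By Theorem~\ref{thm:precise} with $\alpha=1$, and since $d\rho/d\mu_1\in L^2(\mu_1)$, there is a set $\Sigma_\tau$ that is good up to time $\tau$ with $\rho(\Sigma_\tau^c)\lesssim\tau^2$.

\begin{lemma}
Let $\Sigma$ and $\Sigma'$ be good up to times $t$ and $t'$. Then $\Sigma''=\Sigma\cap\Phi(t)^{-1}\Sigma'$ is good up to time $t+t'$, and on it $\Phi(t+\cdot)=\Phi(\cdot)\Phi(t)$. Moreover $\rho(\Sigma''^c)\le\rho(\Sigma^c)+\rho(\Sigma'^c)$.
\end{lemma}

\begin{proof}
Let $f_N=\Phi_N(t)$, and let $f$ be its limit on $\Sigma$. Testing on open sets gives $f_*(\rho|_\Sigma)\le\rho$, which proves the last claim.

Let $F$ be a measurable map into a separable metric space. By Lusin's theorem it is uniformly continuous on a compact set of measure close to $1$. On $\Sigma$, both $f$ and, for large $N$, $f_N$ take values in this compact set outside an event of small measure. Hence $F\circ f_N\to F\circ f$ in measure on $\Sigma$.

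Apply this to $F=\mathbf 1_{\Sigma'}$ and to $F=\mathbf 1_{\Sigma'}\Phi(\cdot)$. Since $(f_N)_*\rho\to\rho$ in total variation, we also have $(\mathbf 1_{\Sigma'}\|\Phi_N-\Phi\|_{C([0,t'];H^\sigma)})\circ f_N\to0$ in measure. The lemma follows from $\Phi_N(t+\cdot)=\Phi_N(\cdot)\circ f_N$.
\end{proof}

Apply the lemma $n$ times with $\tau=T/n$. We get a set that is good up to time $T$ and whose complement has measure $O(T^2/n)$. Letting $n\to\infty$ gives convergence in probability on $[0,T]$, and negative times are treated in the same way. Invariance follows by passing to the limit in $\Phi_N(t)_*\rho\to\rho$. The group property follows from the lemma.

Finally, outside a set of measure $O(T^2/n)$, the trajectory agrees on each interval $[(j-1)\tau,(j+1)\tau]$, $|j|\le n$, with the solution of Theorem~\ref{thm:precise} issued from $\Phi(j\tau)\phi$. So \eqref{sense} holds almost surely on $(-T,T)$, for every $T$.\qed

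\appendix
\section{Divergence of the nonlinearity}

We prove Proposition~\ref{prop:sharp}. Let $X_N=\int_{\Sp}\cN(\Pi_N\phi)$, and project it on the third Wiener chaos of the variables $g_{n,k}$ with $n\ge1$. The term containing $\|\Pi_N\phi\|_{L^2}^2$ carries the factor $g_{0,0}$, so it does not contribute. By \eqref{Adams},
\[
\E|X_N|^2\ge2\int\Big(\sum_{1\le n\le N}d_n\lambda_n^{-2\alpha}P_n\Big)^3\gtrsim\sum_{\substack{M\le N/2\\ M\text{ dyadic}}}M^3\cdot M^{3-6\alpha}\cdot M^{-2}.
\]
This tends to infinity when $\alpha\le\frac23$. Since $X_N$ is a Gaussian polynomial of degree three, the Carbery--Wright inequality \cite{CW} gives $\PP(|X_N|\le\epsilon\|X_N\|_{L^2})\lesssim\epsilon^{1/3}$. Hence $|X_N|\to\infty$ in probability.\qed

\end{document}
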